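\documentclass[a4paper,11pt]{article}
\title{Limits of derived categories of Abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}

\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\lr}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coh}{Coh}

\newtheorem{thm}{Theorem}[section]
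\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We study all the smooth proper Calabi-Yau categories which can be joined by algebraic families to the derived category of an Abelian variety. We show that the endofunctors of such a category form the twisted derived category of an Abelian variety of twice the dimension. This Abelian variety, together with a skew-symmetric biextension, determines the category. It follows that the derived category of an Abelian variety has no exotic smooth proper Calabi-Yau limits, and that derived equivalence is preserved by specialization throughout this deformation class.
\end{abstract}

\section{Introduction}

The derived category of a smooth projective variety $X$ has more deformations than $X$ itself. Toda~\cite{To} constructed the first order deformations of $\Coh(X)$ in all directions of $HH^2(X)$, and proved that Fourier-Mukai transforms extend to them. His basic example is Mukai's equivalence~\cite{Muk} for Abelian varieties, which exchanges gerby and non-commutative directions. This example was extended to formal deformations in~\cite{BBP}, and a non-formal analytic version is studied in~\cite{AB}.

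All these works start from a given variety and deform it. In a moduli space of categories one also has to pass to limits, and much less is known about this. An equivalence between generic fibers spreads over an open subset of the base~\cite{Mo}. For the remaining fibers see~\cite{Hu}, and~\cite{LO} in the case of K3 surfaces. A limit which is given only as a smooth proper dg category comes with no $t$-structure, and with no simple object. Thus we are led to ask:

\begin{center}
``Which categories, and which equivalences, appear in the limit?''
\end{center}

We answer this for the deformation class of Abelian varieties of any dimension, among Calabi-Yau categories. There are two things to do.
\begin{itemize}
\item Find an intrinsic class of categories which contains $D^b(A)$ for every Abelian variety $A$, and which is both open and closed in families.
\item Decide when two categories of this class are equivalent, by an invariant which specializes.
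\end{itemize}

Let $\cC$ be a Calabi-Yau category of dimension $n$ over $\CC$ (Definition~\ref{cy}). The identity component $G$ of its group of autoequivalences is an algebraic group with Lie algebra $HH^1(\cC)$. If $G$ is an Abelian variety, the commutator of two autoequivalences defines a line bundle $\bB$ on $G\times G$, hence a homomorphism $\varphi\colon G\to\hat G$. We call $\cC$ a \textit{non-commutative Abelian variety} if $G$ is an Abelian variety of dimension $2n$ and $\varphi$ is an isogeny. For $\cC=D^b(A)$ we have $G=A\times\hat A$, and these conditions hold. An Abelian subvariety $L\subset G$ of dimension $n$ is called \textit{Lagrangian} if $\bB|_{L\times L}$ is trivial. Our main result is as follows.

\begin{thm}\label{main}
(i) Consider a family of smooth proper dg categories over a connected base, such that the Serre functor of each closed fiber is a shift. If one closed fiber is a non-commutative Abelian variety, then so is every closed fiber.

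(ii) For a non-commutative Abelian variety $\cC$, the map $\varphi$ is an isomorphism, and there is a Brauer class $\alpha$ on $G$ with
$$D^b(G,\alpha)\simeq \Fun(\cC,\cC).$$

(iii) It is equivalent to the twisted derived category of an Abelian variety if and only if $G$ contains a Lagrangian subvariety.

(iv) Two non-commutative Abelian varieties $\cC$, $\cC'$ are equivalent if and only if $(G,\bB)\cong(G',\bB')$. Every such isomorphism is induced by an equivalence.
\end{thm}

\begin{cor}\label{spec}
Let $S$ be a smooth connected affine curve, and let $\cC$, $\cC'$ be families of Calabi-Yau categories over $S$.

(i) Suppose that one closed fiber of $\cC$ is a non-commutative Abelian variety, and that the geometric generic fibers of $\cC$ and $\cC'$ are equivalent. Then $\cC_s\simeq\cC'_s$ for every closed point $s\in S$.

(ii) Suppose that over a dense open subset of $S$ we have $\cC\simeq\Perf(A^{\circ})$ for an Abelian scheme $A^{\circ}$. Then $A^{\circ}$ extends to an Abelian scheme $A\to S$, and $\cC_s\simeq D^b(A_s)$ for every closed point $s\in S$.
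\end{cor}

When both categories are derived categories of Abelian varieties, Theorem~\ref{main} (iv) is the theorem of Polishchuk~\cite{Po} and Orlov~\cite{Or}. The equivalence in (ii) is then the one used in~\cite{Or}. The idea of viewing $D^b(A)$ as a representation of a categorical Heisenberg group, with one model for each Lagrangian subvariety, is due to Polishchuk~\cite{Po}. What is new here is that no geometric model of $\cC$ is assumed, and in general there is none. This is what allows us to treat limits. The Gauss-Manin connection prevents the group $G$ from degenerating, and we then recover the whole category from $G$.

The result has definite limitations. It does not settle the specialization problem for other varieties, since the method needs a large group of autoequivalences. It says nothing about the conjectures of Kawamata and Wang discussed in~\cite{To}. We assume, and do not prove, that the Serre functor of a limit is a shift. Finally we do not determine which pairs $(G,\bB)$ occur. For $G$ of Weil type this last problem is close to Markman's work~\cite{Mar} on Weil classes.

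\section{Families of Calabi-Yau categories}

Let $S=\Spec R$ be of finite type over $\CC$. By a \textit{family} over $S$ we mean the dg category $\cC$ of perfect modules over a smooth proper dg $R$-algebra. Its base change to $T\to S$ is denoted by $\cC_T$. All functors are dg functors, that is, bimodules~\cite{Toe}. The category
$$\eE:=\Fun_S(\cC,\cC)\simeq\cC^{op}\otimes_R\cC$$
is again a family over $S$, and we write $\one\in\eE$ for the identity functor. If $\mathbb{S}\in\eE$ is the Serre functor, then
$$HH^i(\cC/S)=\Hom_{\eE}(\one,\one[i]),\qquad HH_i(\cC/S)=\Hom_{\eE}(\one,\mathbb{S}[-i]).$$
Functors between families have both adjoints. Over $\CC$ the Krull-Schmidt theorem holds in all these categories.

\begin{defi}\label{cy}
A smooth proper dg category $\cC$ over $\CC$ is a Calabi-Yau category of dimension $n$ if
$$\mathbb{S}\cong\one[n],\qquad HH^{<0}(\cC)=0,\qquad HH^0(\cC)=\CC.$$
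A family of Calabi-Yau categories is a family all of whose closed fibers are of this kind.
\end{defi}

If $\cC$, $\cC'$ are Calabi-Yau of dimensions $n$, $n'$, then $\Fun(\cC,\cC')$ is Calabi-Yau of dimension $n+n'$ by the K\"unneth formula.

We use two known theorems. The first combines Kaledin's degeneration theorem (see~\cite{Mat} for the relative form) with Getzler's connection (see also~\cite{PVV}).

\begin{thm}[Kaledin~\cite{Ka}, Getzler~\cite{Ge}]\label{hodge}
Let $\cC$ be a family over a smooth curve $S$. The modules $HH_i(\cC/S)$ are locally free and commute with base change. The periodic cyclic homology $H(\cC):=HP_0(\cC/S)\oplus HP_1(\cC/S)$ is a vector bundle with a connection. It has subbundles $F^i\subset HP_{i \bmod 2}$, zero for $i\gg0$, with
$$F^i/F^{i+2}=HH_i(\cC/S).$$
These structures are functorial and compatible with tensor products. For a smooth projective morphism $X\to S$ we have $H(\Perf(X))=\bigoplus_k H^k_{dR}(X/S)$ with the Gauss-Manin connection, and $F^i\cap H^k_{dR}$ is the step $(k+i)/2$ of the Hodge filtration for $k\equiv i \bmod 2$.
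\end{thm}

An object $E$ of a category over a field $k$ is called \textit{simple} if $\Ext^{<0}(E,E)=0$ and $\Hom(E,E)=k$.

\begin{thm}[To\"en-Vaqui\'e~{\cite[Section 3]{TV}}]\label{moduli}
For a family over $S$, the stack of fiberwise simple objects is a $\mathbb{G}_m$-gerbe over a quasi-separated algebraic space locally of finite type over $S$. The relative tangent space at $E$ is $\Ext^1(E,E)$.
\end{thm}

\begin{lem}\label{const}
Let $\cC$ be a family over a smooth connected curve $S$, such that the Serre functor of each closed fiber is a shift. If one closed fiber is Calabi-Yau of dimension $n$, then all are. Moreover $HH_n(\cC/S)$ is a line bundle, and a local generator $\omega$ gives isomorphisms
$$\cap\,\omega\colon HH^i(\cC/S)\stackrel{\sim}{\lr}HH_{n-i}(\cC/S).$$
\end{lem}
\textit{Proof}. By Theorem~\ref{hodge}, no fiber is zero, and an isomorphism $\one\to\mathbb{S}[-m]$ on one fiber lifts to a neighborhood. Its cone vanishes on a smaller neighborhood. A non-zero object of a proper category is not isomorphic to a non-trivial shift of itself, so $m$ is locally constant. Hence $m=n$ everywhere, and $HH^i(\cC_s)\cong HH_{n-i}(\cC_s)$ has constant dimension. The assertions follow. $\quad$ q.e.d

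\medskip

Next we recall the usual criterion for an equivalence (cf.~\cite{Br}). Let $\dD$ be a Calabi-Yau category. Let $Y$ be a smooth projective variety with a morphism to the moduli space of simple objects of $\dD$. The gerbe of Theorem~\ref{moduli} gives a Brauer class $\beta$ on $Y$ and a twisted object $\pP$ of $\dD_Y$. We choose the sign of $\beta$ so that $M\otimes\pP$ is untwisted for $M\in D^b(Y,\beta)$. Then we have a functor and its left adjoint,
\begin{align*}
\Psi&\colon D^b(Y,\beta)\lr\dD, & \Psi(M)&=\dR\Gamma(Y,M\otimes\pP),\\
\Psi^L&\colon \dD\lr D^b(Y,\beta), & \Psi^L(E)&=\dR\Hom(E,\pP)^{\vee}.
\end{align*}
Here $\dR\Hom(E,\pP)$ is a twisted perfect complex on $Y$. Note that $\Psi(\oO_y)=\pP_y$.

\begin{lem}\label{crit}
(i) A fully faithful functor from a non-zero smooth proper category to $\dD$ is an equivalence.

(ii) If $\Psi^L(\pP_y)\cong\oO_y$ for every closed point $y\in Y$, then $\Psi$ is an equivalence.
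\end{lem}
\textit{Proof}. (i) The image is a component of a semi-orthogonal decomposition. This decomposition is orthogonal by Serre duality, so it defines an idempotent of $HH^0(\dD)=\CC$.

(ii) The counit $\Psi^L\Psi(\oO_y)\to\oO_y$ is non-zero, hence an isomorphism. Thus the cone of the counit is an integral functor which kills every $\oO_y$. Its kernel is zero, so $\Psi$ is fully faithful and (i) applies. $\quad$ q.e.d

\section{Limits of the group of autoequivalences}

In this section $\cC$ is a family of Calabi-Yau categories of dimension $n$ over a smooth connected curve $S$, with function field $K$. Autoequivalences are simple objects of $\eE$, and invertibility is an open condition. So Theorem~\ref{moduli} gives a group algebraic space $\Aut(\cC/S)$. Its fibers are group schemes in characteristic zero, hence smooth. By Lemma~\ref{const} they all have the same dimension $d=\dim HH^1(\cC_s)$.

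At the unit of a closed fiber, $\Aut(\cC/S)$ has embedding dimension at most $d+1$. It has dimension at least $d+1$, because this point is a specialization of the unit of the generic fiber. Therefore $\Aut(\cC/S)$ is smooth over $S$ along the unit section. The identity components of the fibers thus form an open subgroup
$$G\subset\Aut(\cC/S),$$
smooth and of finite type over $S$, with $\Lie G=HH^1(\cC/S)$. At this stage $G$ need not be separated.

\begin{thm}\label{proper}
Suppose that $G_s$ is an Abelian variety for one closed point $s$. Then, after replacing $S$ by a finite cover, there are an Abelian scheme $\gG\to S$ and a surjective \'etale homomorphism $\pi\colon G\to\gG$ which is an isomorphism over a dense open subset of $S$. In particular every $G_s$ is an Abelian variety.
\end{thm}
\textit{Proof}. First we show that $G_K$ is an Abelian variety. The closure of the unit of $G_K$ in $G$ is a normal subgroup, \'etale over $S$. The quotient by it is a smooth separated group scheme with connected fibers (\cite[Section 3]{Ra}, \cite{An}). One of its fibers is proper, so it is proper near that fiber by~\cite[15.7.10]{EGA}. Its generic fiber is $G_K$.

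The Brauer class of the gerbe over $G_{\bar K}$ comes from $H^2(G_{\bar K},\mu_m)$ for some $m>0$, and the pull-back by the multiplication $[m]$ kills this group. Thus, after a finite base change, there is a dense open subset $S^{\circ}\subset S$ with the following properties. The restriction $G^{\circ}$ of $G$ is an Abelian scheme over $S^{\circ}$, and $[m]\colon G^{\circ}\to G^{\circ}$ classifies an untwisted family of autoequivalences. Applying this family to objects of $\cC$, we obtain a functor
$$\rho\colon\cC_{S^{\circ}}\lr\cC_{S^{\circ}}\otimes\Perf(G^{\circ}).$$
By Theorem~\ref{hodge}, one K\"unneth component of the induced map is a horizontal homomorphism
$$\rho^1\colon H(\cC)|_{S^{\circ}}\lr H(\cC)|_{S^{\circ}}\otimes H^1_{dR}(G^{\circ}/S^{\circ}).$$

Fix a point $0\in S\setminus S^{\circ}$, and a generator $\omega$ of $HH_n(\cC/S)$ near $0$. Since $HH_i=0$ for $i>n$, both $F^n=HH_n$ and $F^{n-1}=HH_{n-1}$ are subbundles of $H(\cC)$. As $\rho^1$ respects the filtrations, we have
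$$\theta:=\rho^1(\omega)\in HH_{n-1}(\cC/S^{\circ})\otimes H^0(G^{\circ},\Omega^1_{G^{\circ}/S^{\circ}}).$$
So $\theta$ is a linear map from $\Lie G^{\circ}$ to $HH_{n-1}$. We claim that
$$\theta(v)=\pm m\,v\cap\omega.\qquad(\star)$$
To see this, restrict $\rho$ to the tangent vector $v\colon\Spec K[\varepsilon]\to G_K$ at the unit. We get the first order deformation of the identity functor given by the Hochschild cocycle $mv$. On Hochschild chains, this functor inserts $\varepsilon mv$ in all possible positions. By the Alexander-Whitney formula, the component along $HH_1(K[\varepsilon])=K\,d\varepsilon$ keeps only the insertion next to the initial term, and multiplies it into that term. This is the formula for the cap product, which proves $(\star)$. By Lemma~\ref{const}, $\theta$ is an isomorphism.

Now take a small disc around $0$, and a point $t\ne0$ in it. Let $I\subset H^1(G_t,\CC)$ be the subspace fixed by the local monodromy. The connection on $H(\cC)$ is defined on the whole disc, so it has no monodromy. Hence the image of $\rho^1$ at $t$ lies in $H(\cC)_t\otimes I$. Since $\theta$ is an isomorphism, $I$ contains $H^{1,0}(G_t)$. But $I$ is stable under complex conjugation, so the monodromy is trivial. This holds at every point of $S\setminus S^{\circ}$. By the N\'eron-Ogg-Shafarevich criterion, the N\'eron model $\gG$ of $G_K$ is an Abelian scheme~\cite[7.4]{BLR}. The N\'eron mapping property gives a homomorphism $\pi\colon G\to\gG$, so $\Lie G\subset\Lie\gG$ as lattices in $\Lie G_K$.

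A rational horizontal section of a vector bundle with connection has no poles. Therefore $\rho^1$ extends to a map $H(\cC)\to H(\cC)\otimes H^1_{dR}(\gG/S)$ over $S$. Thus $\theta$ maps $\Lie\gG$ into $HH_{n-1}(\cC/S)$. By $(\star)$ and Lemma~\ref{const}, the inverse image of the latter lattice is $HH^1(\cC/S)=\Lie G$. So $\Lie G=\Lie\gG$, and $\pi$ is \'etale. On each fiber it is an isogeny of connected algebraic groups. $\quad$ q.e.d

\section{Non-commutative Abelian varieties}

Let $\cC$ be a Calabi-Yau category of dimension $n$ over $\CC$, such that $G=\Aut^0(\cC)$ is an Abelian variety. We write its group law additively. Let $\kK$ be the universal twisted object of $\eE_G$, and $\kK_g$ the autoequivalence corresponding to $g\in G$. Unless a point is said to be fixed, a formula containing $g,h,\dots$ means an isomorphism of objects over the product of the parameter spaces.

The commutator $\kK_g\kK_h\kK_g^{-1}\kK_h^{-1}$ is an untwisted object over $G\times G$, and its classifying map to $G$ is zero. Hence there is a line bundle $\bB$ on $G\times G$ such that
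$$\kK_g\kK_h\kK_g^{-1}\cong\kK_h\otimes\bB(g,h).$$
It is trivial on both axes, and $\bB(h,g)\cong\bB(g,h)^{-1}$. So $\varphi(g):=\bB(g,\ast)$ defines a homomorphism $\varphi\colon G\to\hat G$. The same construction works over a base whenever $G$ is commutative.

\begin{defi}
We say that $\cC$ is a non-commutative Abelian variety if $G$ is an Abelian variety of dimension $2n$ and $\varphi$ is an isogeny.
\end{defi}

As in Section 2, the object $\kK$ defines a Brauer class $\alpha$ and a functor
$$\Phi\colon D^b(G,\alpha)\lr\eE,\qquad\Phi(\oO_g)=\kK_g.$$
By the definition of $\bB$, we have functorially in $M$
$$\kK_h\circ\Phi(M)\circ\kK_h^{-1}\cong\Phi(M\otimes\bB(h,\ast)).\qquad(\diamondsuit)$$

We will use the following consequence of the computation of the cohomology of the Poincar\'e bundle~\cite[Section 13]{Mum}. Suppose that $\varphi$ is an isogeny, and let $p\colon T\to G$ be a finite homomorphism from an Abelian variety. Then $g\mapsto\bB(p(\ast),g)$ is a surjective homomorphism $G\to\hat T$. If $Z$ is its kernel, flat base change gives
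$$\dR\mathrm{pr}_{G\ast}(p\times\mathrm{id})^{\ast}\bB\cong\oO_Z[-\dim T].\qquad(\spadesuit)$$

\begin{prop}\label{end}
If $\cC$ is a non-commutative Abelian variety, then $\Phi$ is an equivalence and $\varphi$ is an isomorphism. In particular
$$HH^{\ast}(\cC)=\bigwedge\nolimits^{\ast}HH^1(\cC),\qquad\Hom^{\ast}(\one,\kK_g)=0\quad(g\neq0).$$
\end{prop}
\textit{Proof}. Let $Q=\dR\Hom(\one,\kK)$, a twisted perfect complex on $G$. Conjugation by $\kK_h$ is an autoequivalence of $\eE$ which fixes $\one$. So it gives an isomorphism $Q_g\cong Q_g\otimes\bB(h,g)$ on $G\times G$. Pushing forward along $h$ and using $(\spadesuit)$, we get
$$Q\otimes\dR\Gamma(G,\oO_G)\cong Q\otimes\oO_{\ker\varphi}[-2n].$$
The left hand side contains $Q$ as a direct summand, and $\ker\varphi$ is finite and reduced. Therefore $\Phi^L(\one)=Q^{\vee}$ is a direct sum of objects $\oO_g[j]$ with $g\in\ker\varphi$.

Fix one summand $\oO_g[j]$. Let $x\colon\one\to\kK_g[j]$ be adjoint to the projection onto it, and let $\tau$ be a generator of $\Ext^{2n}(\oO_g,\oO_g)$. The composition of $\tau$ with the projection is non-zero, so
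$$0\neq\Phi(\tau)\circ x\in\Hom(\one,\kK_g[j+2n]).$$
The Serre functor of $\eE$ is $[2n]$. Hence there is $y\colon\kK_g[j]\to\one$ such that $\Phi(\tau)\circ x\circ y$ has non-zero trace. Then $x\circ y$ is a non-zero element of $\End(\kK_g)=\CC$. Since $\one$ is indecomposable, $x$ is an isomorphism. As $g$ has finite order, say $r$, we get $\one\cong\one[rj]$. Thus $j=0$ and $g=0$. Since $\Hom(\one,\one)=\CC$, there is exactly one summand, that is, $\Phi^L(\one)\cong\oO_0$.

For a fixed $h$ we have $\dR\Hom(\kK_h,\kK_g)\cong\dR\Hom(\one,\kK_h^{-1}\kK_g)$, which is locally a translate of $Q$. Hence $\Phi^L(\kK_h)\cong\oO_h$, and $\Phi$ is an equivalence by Lemma~\ref{crit}. The two displayed statements follow.

Finally fix $h\in\ker\varphi$. By $(\diamondsuit)$, conjugation by $\kK_h$ is isomorphic to the identity of $\eE\simeq\cC^{op}\otimes\cC$. These two functors are exterior products whose second factors are $\kK_h$ and $\one$. By the K\"unneth formula $\Hom^{\ast}(\one,\kK_h)\ne0$, so $h=0$. $\quad$ q.e.d

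\section{Lagrangian subvarieties and point-like objects}

In this section $\cC$ is a non-commutative Abelian variety of dimension $n$, and $L\subset G$ is Lagrangian. We will construct an object of $\cC$ which behaves like the structure sheaf of a point, by averaging over $L$. First we normalize the action of $L$.

\begin{lem}\label{lift}
There are an isogeny $p\colon T\to L$ and an untwisted family $\tT$ of autoequivalences, classified by $p$, such that $\tT_t\tT_u\cong\tT_{t+u}$ on $T\times T$.
\end{lem}
\textit{Proof}. As in the proof of Theorem~\ref{proper}, choose $p$ so that an untwisted family $\tT$ exists. Then $\tT_t\tT_u\cong\tT_{t+u}\otimes N(t,u)$ for a line bundle $N$ which is trivial on the axes. Since $\bB$ is trivial on $L\times L$, we have $N(t,u)\cong N(u,t)$. So $N$ corresponds to a symmetric homomorphism $T\to\hat T$. By the Appell-Humbert theorem, there is a line bundle $M$ on $T$ with
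$$N(t,u)\cong M_{t+u}\otimes M_t^{-1}\otimes M_u^{-1}.$$
Replace $\tT$ by $\tT\otimes M$. $\quad$ q.e.d

\medskip

Define the averaging functor $\Pi:=\dR\Gamma(T,\tT)\in\eE$. By Lemma~\ref{lift},
$$\tT_t\circ\Pi\cong\Pi\boxtimes\oO_T\cong\Pi\circ\tT_t.\qquad(\clubsuit)$$

\begin{lem}\label{pi}
$\Pi$ is a non-zero direct sum of simple objects of $\eE$, and $\Hom^{\ast}(\Pi,\kK_h)=0$ for $h\notin L$.
\end{lem}
\textit{Proof}. We have $\tT=p^{\ast}\kK\otimes M$ for a twisted line bundle $M$ on $T$. Thus $\Pi=\Phi(V)$, where $V=p_{\ast}M$ is a twisted vector bundle on $L$, regarded as a sheaf on $G$. For $\gamma\in\ker p$ we have $\tT_{t+\gamma}\cong\tT_t\tT_{\gamma}\cong\tT_t$. Hence all the translates of $M$ by $\ker p$ are isomorphic, and $p^{\ast}V$ is a direct sum of copies of $M$. So $\End(V)$ is the algebra of invariants of a finite group acting on a matrix algebra, and it is semisimple. Therefore $V$ is a direct sum of sheaves with only scalar endomorphisms. Now apply Proposition~\ref{end}. $\quad$ q.e.d

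\medskip

For $P\in\cC$, let $P\boxtimes P^{\vee}\in\eE$ be the functor $E\mapsto\dR\Hom(P,E)\otimes P$. For any $F\in\eE$ we have $\Hom^{\ast}(P\boxtimes P^{\vee},F)=\Hom^{\ast}(P,F(P))$.

\begin{prop}\label{point}
There is a simple object $P_0\in\cC$ such that $\kK_h(P_0)\cong P_0$ for each $h\in L$, and $\Hom^{\ast}(P_0,\kK_h(P_0))=0$ for each $h\notin L$.
\end{prop}
\textit{Proof}. Choose $E\in\cC$ such that $P:=\Pi(E)$ is non-zero, and put $F=P\boxtimes P^{\vee}$. By $(\clubsuit)$ we have $\tT_t(P)\cong P\boxtimes\oO_T$. Hence
$$\tT_t\circ F\circ\tT_t^{-1}\cong F\boxtimes\oO_T,\qquad\tT_t\circ F\cong F\boxtimes\oO_T.$$
Write $F=\Phi(M)$. By $(\diamondsuit)$, the first isomorphism says that $M\otimes\bB(p(t),\ast)\cong M\boxtimes\oO_T$. Pushing forward along $T$ and using $(\spadesuit)$, we see that $M$ is a direct summand of
$$M':=M\otimes\oO_Z[-n].$$
Here $Z\subset G$ is a subgroup of dimension $n$ containing $L$, so it is a finite disjoint union of cosets $L+g$. Pushing the second isomorphism forward along $T$, we see that $F$ is a direct summand of $\Pi\circ F$. Therefore $F$ is a direct summand of $\Pi\circ\Phi(M')$.

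The object $M'$ is a direct image from $Z$. Its part on $L+g$ is a direct summand of a direct image under the finite \'etale map $t\mapsto p(t)+g$. The functor $\Phi$ takes such a direct image to $\dR\Gamma(T,N\otimes\tT)\circ\kK_g$ for some $N\in D^b(T)$. By $(\clubsuit)$,
$$\Pi\circ\dR\Gamma(T,N\otimes\tT)\circ\kK_g\cong\dR\Gamma(T,N)\otimes(\Pi\circ\kK_g).$$
Thus $F$ is a direct summand of a finite sum of shifts of objects $\Pi\circ\kK_g$. By Lemma~\ref{pi}, each indecomposable summand of $F$ is simple, and is orthogonal to $\kK_h$ for all $h$ outside one coset of $L$.

Let $P_0$ be an indecomposable summand of $P$, and put $B=\Ext^{\ast}(P_0,P_0)$. For $j\neq0$ no composition $P_0\to P_0[j]\to P_0$ is invertible. So the radical of $B^0$ together with the elements of non-zero degree spans an ideal of codimension one in $B$. This ideal is finite dimensional and spanned by nilpotent elements, hence nilpotent. The graded endomorphism algebra of $P_0\boxtimes P_0^{\vee}$ is $B\otimes B^{op}$, so this object is indecomposable. It is a summand of $F$, hence simple. It follows that $B^{<0}=0$ and $B^0=\CC$. Moreover
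$$\Hom^{\ast}(P_0,\kK_h(P_0))=\Hom^{\ast}(P_0\boxtimes P_0^{\vee},\kK_h)$$
vanishes outside one coset of $L$. It does not vanish for $h=0$, so this coset is $L$.

Finally, $L(\CC)$ permutes the finitely many isomorphism classes of indecomposable summands of $P$. It is a divisible group, so it fixes each of them. $\quad$ q.e.d

\begin{prop}\label{model}
Let $A=G/L$. There are a Brauer class $\beta$ on $A$ and an equivalence
$$\Psi\colon D^b(A,\beta)\stackrel{\sim}{\lr}\cC,\qquad\Psi(\oO_{g+L})\cong\kK_g(P_0).$$
\end{prop}
\textit{Proof}. The group $G$ acts on the moduli space of simple objects of $\cC$. The stabilizer of $P_0$ is reduced, so it equals $L$ by Proposition~\ref{point}. Hence the orbit map gives a monomorphism from $A$ to this moduli space. Let $\beta$, $\pP$ and $\Psi$ be as in Section 2.

The rest is Bridgeland's argument~\cite[Section 5]{Br}. Put $M=\Psi^L(\pP_y)$ for $y\in A$. By Proposition~\ref{point}, $M$ is supported at $y$. By Serre duality,
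$$\Hom^i(M,\oO_y)=\Ext^i(\pP_y,\pP_y)$$
vanishes unless $0\le i\le n$. So a minimal free complex representing $M$ at $y$ lies in degrees $[-n,0]$. Since $\dim A=n$, the acyclicity lemma shows that $M$ is a sheaf. Let $I$ be the kernel of the counit $M\to\oO_y$. As $\Hom(M,\oO_y)=\CC$, there is an exact sequence
$$0\lr\Hom(I,\oO_y)\lr\Ext^1(\oO_y,\oO_y)\lr\Ext^1(\pP_y,\pP_y).$$
The last arrow is the differential of our monomorphism, so it is injective. Hence $I=0$, and Lemma~\ref{crit} applies. $\quad$ q.e.d

\section{Proof of the main theorem}

We first complete the study of families over a curve.

\begin{prop}\label{family}
Let $\cC$ be a family of Calabi-Yau categories over a smooth connected curve $S$, and suppose that one closed fiber is a non-commutative Abelian variety. Then every closed fiber is a non-commutative Abelian variety, and $G\to S$ is an Abelian scheme.
\end{prop}
\textit{Proof}. Both assertions can be checked after a finite base change. So we may assume that we have $\pi\colon G\to\gG$ as in Theorem~\ref{proper}. Its kernel $E$ is \'etale and of finite type over $S$, and it is trivial over a dense open subset. The commutator map $G\times_SG\to G$ factors through $E$. The fibers of its source are connected, so $G$ is commutative. In particular $\bB$ is defined on $G\times_SG$.

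Some integer $r>0$ kills $E$, so the multiplication by $r$ on $G$ factors through a homomorphism $\mu\colon\gG\to G$. It is an isogeny on each fiber. The line bundle $(\mu\times\mu)^{\ast}\bB$ defines a homomorphism of Abelian schemes $\gG\to\hat{\gG}$, whose fiber at $s$ is $\hat\mu_s\circ\varphi_s\circ\mu_s$. This is an isogeny for one $s$, hence for all $s$. So each $\varphi_s$ is an isogeny. Since $\dim G_s=2n$ for all $s$, the first assertion follows.

Let $g\in E_s$. \'Etale locally on $S$, there is a section of $E$ through $g$, and it lifts to a family of autoequivalences. This section is generically zero, so $\Hom^{\ast}(\one,\kK_g)\neq0$ by semicontinuity. By Proposition~\ref{end} we have $g=0$. Hence $\pi$ is an isomorphism. $\quad$ q.e.d

\medskip

\textit{Proof of Theorem~\ref{main}}. (i) Any two closed points of the base are joined by a chain of images of smooth connected curves. So this follows from Lemma~\ref{const} and Proposition~\ref{family}.

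(ii) This is Proposition~\ref{end}.

(iii) One direction is Proposition~\ref{model}. Conversely, if $\cC\simeq D^b(A,\beta)$, then $\dim A=n$, and the tensor products with line bundles of degree zero form a Lagrangian subvariety $\hat A\subset G$.

(iv) An equivalence clearly induces an isomorphism of pairs. Conversely, let $f\colon G\to G'$ be an isomorphism with $(f\times f)^{\ast}\bB'\cong\bB$. Then $\cC$ and $\cC'$ have the same dimension $n$, and
$$\dD:=\Fun(\cC,\cC')$$
is a Calabi-Yau category of dimension $2n$. The group $G\times G'$ acts on it by
$$(g,g')\colon F\longmapsto\kK'_{g'}\circ F\circ\kK_g^{-1}.$$
By the K\"unneth formula and Proposition~\ref{end}, the homomorphism $G\times G'\to\Aut^0(\dD)$ is injective. Since $\dim HH^1(\dD)=4n$, it is an isomorphism. The commutator bundle of $\dD$ is $\bB^{-1}\boxtimes\bB'$. Therefore $\dD$ is a non-commutative Abelian variety, and the graph $L$ of $f$ is Lagrangian.

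Let $P\in\dD$ be the object given by Proposition~\ref{point}. For each $g\in G$ it satisfies
$$\kK'_{f(g)}\circ P\cong P\circ\kK_g,$$
and $\Hom^{\ast}(P\circ\kK_g,P)=0$ if $g\neq0$. By Proposition~\ref{model}, $\Ext^{\ast}(P,P)$ is the exterior algebra on the tangent space of $(G\times G')/L$. Consider the algebra homomorphism
$$P\circ\colon HH^{\ast}(\cC)\lr\Ext^{\ast}(P,P).$$
In degree one it is, up to sign, the differential of the isomorphism $G\times\{0\}\to(G\times G')/L$. Both sides are exterior algebras, so it is an isomorphism.

Let $P^R$ be the right adjoint of the functor $P$. We have shown that the unit $\one\to P^R\circ P$ induces an isomorphism
$$\Hom^{\ast}(\kK_g,\one)\stackrel{\sim}{\lr}\Hom^{\ast}(\kK_g,P^R\circ P)=\Hom^{\ast}(P\circ\kK_g,P)$$
for every $g\in G$. By Proposition~\ref{end}, the cone of the unit corresponds to an object of $D^b(G,\alpha)$ with empty support. So $P$ is fully faithful, and it is an equivalence by Lemma~\ref{crit} (i). It induces $f$ by construction. $\quad$ q.e.d

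\medskip

\textit{Proof of Corollary~\ref{spec}}. (i) After a finite base change, the equivalence is defined over a dense open subset $S^{\circ}\subset S$. By Proposition~\ref{family}, $G$ and $G'$ are Abelian schemes over $S$. The equivalence gives an isomorphism $f\colon G\to G'$ over $S^{\circ}$ with $\hat f\circ\varphi'\circ f=\varphi$. Abelian schemes are N\'eron models, so $f$ extends to an isomorphism over $S$, and the equality continues to hold. Now apply Theorem~\ref{main} (iv) to each fiber.

(ii) Translations and tensor products with line bundles give an injective homomorphism $A^{\circ}\times\hat A^{\circ}\to G$ over the open subset. Since $HH^1=H^0(T)\oplus H^1(\oO)$ has rank $2n$, it is an isomorphism. If $\mathcal{U}$ is the Poincar\'e bundle, then up to inversion
$$\bB((a,\xi),(a',\xi'))\cong\mathcal{U}(a,\xi')\otimes\mathcal{U}(a',\xi)^{-1},$$
so these fibers are non-commutative Abelian varieties. By Proposition~\ref{family}, $A^{\circ}\times\hat A^{\circ}$ has good reduction everywhere, and hence so does $A^{\circ}$. Apply (i) with $\cC'=\Perf(A)$. $\quad$ q.e.d

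\section{Examples}

We say that two Calabi-Yau categories are \textit{deformation equivalent} if they are joined by a chain of families of Calabi-Yau categories over connected bases.

\subsection*{Elliptic curves}
In dimension one, no new category appears.

\begin{cor}
A Calabi-Yau category which is deformation equivalent to the derived category of an elliptic curve is itself the derived category of an elliptic curve.
\end{cor}
\textit{Proof}. The class $c_1(\bB)$ is a symmetric bilinear form on $H_1(G,\mathbb{Z})$, preserved by the complex structure $J$. By Proposition~\ref{family}, these lattices form a local system over each curve of the chain. For an elliptic curve with first homology $H$, the lattice is $H\otimes\mathbb{Z}^2$ with the product of two symplectic forms, and $J$ acts on the first factor.

The orthogonal Lie algebra is $\mathfrak{sl}(H_{\mathbb{R}})\oplus\mathfrak{sl}_2(\mathbb{R})$. If an element $a\otimes1+1\otimes b$ of it has square $-1$, then $a=0$ or $b=0$. By continuity, $J$ acts on the first factor all along the chain. So $H\otimes(1,0)$ always defines a Lagrangian subvariety. Now use Proposition~\ref{model} and the vanishing of the Brauer group of a curve. $\quad$ q.e.d

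\subsection*{Non-commutative Abelian surfaces}
Let $A$ be an Abelian surface. One can deform the derived category of its Kummer surface together with the residual $\mathbb{Z}/2$-action, and pass to the invariant category. This gives smooth proper families of Calabi-Yau categories containing $D^b(A)$; see~\cite[Example 3.20]{Pe} and the references there.

Theorem~\ref{main} applies to all their fibers, and to every Calabi-Yau limit of these fibers, whether or not it comes from the same construction. Each such category $\cC$ is determined by an Abelian fourfold $G$ with a skew-symmetric isomorphism $G\cong\hat G$. It is the twisted derived category of an Abelian surface exactly when $G$ contains a Lagrangian surface. In every case $\cC^{op}\otimes\cC$ is a twisted derived category of $G$.

\end{document}
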